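\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\rord}{r_{<}}

\begin{document}

\title{Ordered Ramsey numbers revisited}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Conlon, Fox, Lee and Sudakov proved that almost every ordered matching on $n$ vertices has ordered Ramsey number at least $n^{c\log n/\log\log n}$. We give a short proof of this theorem, replacing the induction used in earlier arguments by a count of common prefixes. Combining the same count with a new random coloring, we improve the bound to $n^{c\log n}$, which is best possible up to the value of $c$. We also give a short proof of their general upper bounds for ordered Ramsey numbers.
\end{abstract}

\section{Introduction}

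The {\it Ramsey number} $r(H)$ of a graph $H$ is the least $N$ for which a monochromatic copy of $H$ appears whenever the edges of $K_N$ are colored red and blue. For complete graphs this number is exponential: Erd\H{o}s~\cite{E47} showed that
\begin{equation} \label{eq:erdos}
r(K_k) > 2^{k/2} \quad \text{for all } k \geq 3.
\end{equation}
For graphs of bounded degree, on the other hand, it is linear in the number of vertices~\cite{CRST83}.

An {\it ordered graph} is a graph with a linear order on its vertices. Its {\it ordered Ramsey number} $\rord(H)$ is defined in the same way as $r(H)$, except that $K_N$ has vertex set $[N] = \{1, \dots, N\}$ and the copy of $H$ must respect the order. Similarly, $\rord(H,F)$ is the least $N$ which forces a red copy of $H$ or a blue copy of $F$. These numbers were first studied systematically by Conlon, Fox, Lee and Sudakov~\cite{CFLS17} and by Balko, Cibulka, Kr\'al and Kyn\v{c}l~\cite{BCKK20}. Both groups discovered that even a matching can have superpolynomial ordered Ramsey number. The main theorem of~\cite{CFLS17} (Theorems~1.1 and~2.3 there) is as follows, where logarithms are binary unless a base is shown.

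\begin{theorem} \label{thm:main}
There is a constant $c > 0$ such that, for every even $n \geq 4$, some ordered matching $M$ on $n$ vertices satisfies
\[\rord(M) \geq n^{c \log n/\log\log n}.\]
Moreover, a uniformly random perfect matching on $[n]$ asymptotically almost surely satisfies this bound with $c = 1/20$.
\end{theorem}

The known proofs color a complete graph by an iterated product of a Ramsey coloring, a construction going back to Abbott~\cite{A72}, and then argue by induction on the number of factors. In~\cite{CFLS17}, the induction runs over subintervals of the matching and treats their large and small pieces separately. The shortest treatments we know are due to Bourneuf, Cocquet, Tang and Thomass\'e~\cite{BCTT25} and to Li~\cite{L26}. They bound the effect of one product on the size of a complete interval minor and solve the resulting recurrence.

Our proof uses the same coloring, but needs no induction or recurrence. We regard the vertices as words and assign to each block of the matching the longest prefix shared by its words. The order forces many of these prefixes to be distinct, while the coloring allows only a few. Both observations have counterparts in the inductive step of~\cite{BCTT25, L26}, so the saving over those papers is more modest than the saving over~\cite{CFLS17}. However, the first observation now makes no reference to the coloring, and this leaves us free to use a better one.

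\begin{theorem} \label{thm:sharp}
A uniformly random perfect matching $M$ on $[n]$ asymptotically almost surely satisfies
\[\rord(M) \geq n^{\log n/750}.\]
\end{theorem}

Every ordered matching on $n$ vertices has $\rord(M) \leq n^{\lceil \log n \rceil}$ by~\cite[Theorem~1.2]{CFLS17}. Theorem~\ref{thm:sharp} therefore solves, up to the constant in the exponent, the problem of closing the gap for matchings, which was posed in~\cite[Problem~6.2]{CFLS17} and repeated in the survey~\cite{B25}. To our knowledge, the factor $\log\log n$ had not been improved before.

The other principal results of~\cite{CFLS17} are two general upper bounds (Theorems~1.3 and~1.5 there). A graph is {\it $d$-degenerate} if its vertices can be listed so that each has at most $d$ neighbors earlier in the list. The {\it interval chromatic number} of an ordered graph is the least number of independent intervals which partition its vertices.

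\begin{theorem} \label{thm:upper}
Let $1 \leq d \leq n$ and let $H$ be a $d$-degenerate ordered graph with $n$ vertices and interval chromatic number $\chi \geq 2$. Then
\[\rord(H) \leq n^{14 d \log \chi} \qquad \text{and} \qquad \rord(H) \leq 2^{12 d \log^2(2n/d)}.\]
\end{theorem}

The original proof builds many sets with low density between each pair and then applies either a second embedding lemma or a theorem of Erd\H{o}s and Szemer\'edi. We will see that one sparse pair at a time suffices for both bounds.

Section~\ref{sec:matchings} contains the whole proof of Theorem~\ref{thm:main}, for which the only outside input is~\eqref{eq:erdos}. We prove Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp} and Theorem~\ref{thm:upper} in Section~\ref{sec:general}, and close with some remarks and open problems. The constants have not been optimized.

\section{Matchings} \label{sec:matchings}

Call an ordered graph {\it $m$-linked} if its vertices can be partitioned into $m$ intervals, the {\it blocks}, with an edge between every two of them. In the language of~\cite{BCTT25, F13}, the graph has $K_m$ as an interval minor. For example, order the pairs $(a,b) \in [m]^2$ with $a \neq b$ lexicographically and match $(a,b)$ with $(b,a)$. As in~\cite[Lemma~2.2]{CFLS17}, a random matching does almost as well.

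\begin{lemma} \label{lem:linked}
A uniformly random perfect matching on $[n]$ is asymptotically almost surely $m$-linked, where $m = \lfloor \sqrt{n}/\log n \rfloor$.
\end{lemma}

\begin{proof}
Cut $[n]$ into $m$ intervals of size at least $b = \lfloor \sqrt{n} \log n \rfloor$ and fix two of them, $A$ and $B$. Reveal the edges meeting $A$ one at a time. This takes at least $b/2$ steps and, until $B$ is hit, each step hits it with probability at least $b/n$. So $B$ is missed with probability at most $e^{-b^2/2n} = o(1/n)$, and there are fewer than $n$ pairs of intervals.
\end{proof}

We will color the complete graph on the set $[s]^t$ of words of length $t$, ordered lexicographically. The {\it stem} of a nonempty set of words is their longest common prefix, which may be empty. We write $I < J$ if every word in $I$ precedes every word in $J$.

\begin{lemma} \label{lem:stems}
Any nonempty subsets $I_1 < \dots < I_m$ of $[s]^t$ have at least $m/s$ distinct stems.
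\end{lemma}

\begin{proof}
Suppose that $I < J$ have the same stem $w$, which must then have length less than $t$. The letter following $w$ is larger in the last word of $I$ than in the first, since otherwise the stem would be longer. Hence it is also larger in the first word of $J$ than in the first word of $I$. As there are $s$ letters, at most $s$ of the sets have stem $w$.
\end{proof}

In a product coloring, the blocks of a monochromatic graph can have only a few stems. This gives the following bound.

\begin{theorem} \label{thm:product}
If $s < r(K_k)$ and $m > s k^t$, then every $m$-linked ordered graph $H$ has $\rord(H) > s^t$.
\end{theorem}

\begin{proof}
Let $\varphi$ be a coloring of the pairs in $[s]$ with no monochromatic $K_k$. Give two words $x, y \in [s]^t$ the color $\varphi(x_i, y_i)$, where $i$ is the first position at which they differ. Suppose that there is a monochromatic copy of $H$, say in red, and let $T$ be the tree of all prefixes of the stems of its blocks.

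If $wa$ and $wb$ are in $T$, for distinct letters $a$ and $b$, then all words in one block begin with $wa$ and all words in another begin with $wb$. Every pair between these blocks has color $\varphi(a,b)$ and one such pair is an edge of the copy, so $\varphi(a,b)$ is red. The children of $w$ in $T$ thus correspond to a red clique in $\varphi$, and there are at most $k-1$ of them. By Lemma~\ref{lem:stems},
\[m/s \leq |T| \leq 1 + (k-1) + \dots + (k-1)^t \leq k^t,\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n$, take $k = \lfloor \log n \rfloor$, $s = \lceil n^{1/4} \rceil$ and $t = \lceil \log n/(5 \log\log n) \rceil$. Then $s < r(K_k)$ by~\eqref{eq:erdos} and $s k^t \leq 2 n^{9/20} \log n < \lfloor \sqrt{n}/\log n \rfloor$. By Lemma~\ref{lem:linked} and Theorem~\ref{thm:product}, almost every $M$ satisfies $\rord(M) > s^t \geq n^{\log n/(20 \log\log n)}$. Since $\rord(M) \geq n$, decreasing $c$ covers the finitely many remaining values of $n$.
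\end{proof}

\section{A sharp bound} \label{sec:sharp}

The factor $\log\log n$ arises because every coloring of $K_s$ has monochromatic cliques of order $\Omega(\log s)$, and this loss is incurred at each of the $t$ positions. To reduce it to a constant per position, we will color only a sparse random set of pairs at each stage and postpone the rest. Removing random rectangles at every scale is an idea of Fox~\cite{F13}, and keeping both colors available for an edge until a later stage appears in the work of Li~\cite{L26}. As in Erd\H{o}s' construction of graphs with large girth and chromatic number~\cite{E59}, we need the random pairs to be rare in small sets and unavoidable in large ones.

\begin{theorem} \label{thm:marks}
Let $t$ be sufficiently large and $s = 10^t$. There is a two-coloring of the complete graph on $[s]^t$ with no monochromatic $s^7$-linked subgraph.
\end{theorem}

Let $p = s^{-3}$. Independently for each pair of distinct words of the same length $i \in [t]$, {\it mark} the pair red with probability $p$, mark it blue with probability $p$ and otherwise leave it unmarked. Two words in $[s]^t$ receive the color of their shortest marked pair of prefixes, or red if there is none.

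Two distinct words of the same length are {\it settled} if they have a marked pair of prefixes, possibly the words themselves. They are {\it open} if they have no marked pair of proper prefixes. Note that if an open pair $\{u,v\}$ is marked, then every edge from a word beginning with $u$ to a word beginning with $v$ has the color of that mark.

Let $\omega_i$ be the largest number of pairwise settled words of length $i$, so that $\omega_0 = 1$. If a set of words of length $i \geq 1$ contains no open pair, then deleting their last letters leaves distinct, pairwise settled words, so the set has size at most $\omega_{i-1}$. By Tur\'an's theorem, a graph with $\ell$ vertices and $f$ edges has an independent set of size at least $\ell^2/(\ell + 2f)$. Therefore, if $\ell$ words of length $i$ contain $f$ open pairs, then
\begin{equation} \label{eq:turan}
\ell^2 \leq \omega_{i-1} (\ell + 2f).
\end{equation}
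We will use this inequality twice. In the next two lemmas, asymptotic statements refer to $t \rightarrow \infty$.

\begin{lemma} \label{lem:small}
Asymptotically almost surely, $\omega_j \leq 9^j$ for all $j \leq t$.
\end{lemma}

\begin{proof}
Call a set of nonempty words {\it closed} if it contains all nonempty prefixes of its members. A closed set of size $r$ is described by a rooted plane tree with $r$ edges and a letter on each edge, so there are at most $(4s)^r$ such sets. The probability that, for some $1 \leq r \leq s$, a closed set of size $r$ contains $r$ marked pairs is thus at most
\[\sum_{r=1}^{s} (4s)^r \binom{\binom{r}{2}}{r} (2p)^r \leq \sum_{r=1}^s (4 e s r p)^r \leq \sum_{r=1}^s (4e/s)^r = o(1).\]
Assume that this does not happen and suppose that $j \leq t$ is minimal with $\omega_j > 9^j$. Let $K$ consist of $9^j + 1$ pairwise settled words of length $j$ and let $T$ be the set of their nonempty prefixes. Its size $r$ is at most $t(9^t + 1) \leq s$, so $T$ contains fewer than $r$ marked pairs.

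For $1 \leq i \leq j$, let $\ell_i$ be the number of words of length $i$ in $T$. Given an open pair $\{u,v\}$ of these words, extend $u$ and $v$ to members of $K$. The extensions have a marked pair of prefixes, whose length is at least $i$ because $\{u,v\}$ is open. This marked pair lies in $T$ and determines $\{u,v\}$. Hence there are fewer than $r$ open pairs of length $i$ in $T$, and~\eqref{eq:turan} gives $\ell_i^2 \leq 9^{i-1} \cdot 3r$. Summing over $i$,
\[r = \sum_{i=1}^j \ell_i \leq \sqrt{3r} \sum_{i=1}^j 3^{i-1} < \frac{\sqrt{3r}}{2} \cdot 3^j.\]
So $r < 9^j$, which contradicts $K \subseteq T$.
\end{proof}

It follows that a large set of words contains many open pairs, too many for all of them to escape being marked.

\begin{lemma} \label{lem:large}
Asymptotically almost surely, for every $i \in [t]$, every set of $s^5$ words of length $i$ contains an open pair marked red and an open pair marked blue.
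\end{lemma}

\begin{proof}
Put $\ell = s^5$, fix $i$ and reveal the marks on words of length less than $i$. They determine $\omega_{i-1}$ and the open pairs of length $i$. If $\omega_{i-1} \leq s/t$, then~\eqref{eq:turan} shows that any $\ell$ words of length $i$ contain at least $\frac{\ell}{2}(t s^4 - 1) \geq \ell t s^4/4$ open pairs. The conditional probability that none of them is marked in a given color is at most $e^{-p \ell t s^4/4} = e^{-\ell t s/4}$. There are at most $s^{t\ell}$ sets to consider, so the probability that $\omega_{i-1} \leq s/t$ and the conclusion fails for $i$ is at most
\[2 \big(s e^{-s/4}\big)^{t \ell} = o(1/t).\]
Since $9^t \leq s/t$, summing over $i$ and applying Lemma~\ref{lem:small} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marks}]
Fix marks satisfying Lemma~\ref{lem:large} and consider any $s^7$-linked subgraph. By Lemma~\ref{lem:stems}, its blocks have at least $s^6$ distinct stems. At least $s^6/(t+1) \geq s^5$ of these have the same length, which is necessarily positive. Two of them form an open pair marked blue, so the subgraph has a blue edge between the corresponding blocks. In the same way, it has a red edge.
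\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $t = \lfloor \frac{1}{15} \log_{10} n \rfloor$ and $s = 10^t$, so that $s^7 \leq n^{7/15}$. Merging consecutive blocks in Lemma~\ref{lem:linked}, we see that $M$ is asymptotically almost surely $s^7$-linked. In that case, Theorem~\ref{thm:marks} gives $\rord(M) > 10^{t^2}$. This is at least $n^{\log n/750}$ for large $n$, because $225 \log 10 < 750$.
\end{proof}

\section{General graphs} \label{sec:general}

We now prove Theorem~\ref{thm:upper}. Throughout this section, $H$ is a $d$-degenerate ordered graph on $n$ vertices. We start from the greedy embedding of Graham, R\"odl and Ruci\'nski~\cite{GRR00}, which is also the first step in~\cite{CFLS17}.

\begin{lemma} \label{lem:greedy}
Let $q$ and $R$ be positive integers. If a coloring of the complete graph on $[n^2 q^d R]$ has no red copy of $H$, then there are sets $A$ and $B$ of size at least $R$, one lying entirely before the other, such that each vertex of $A$ has fewer than $|B|/q$ red neighbors in $B$.
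\end{lemma}

\begin{proof}
Cut the vertex set into $n$ equal intervals and assign them, in order, to the vertices $v$ of $H$ as candidate sets $C_v$. Embed the vertices following a list which witnesses the degeneracy. To embed $v$, choose a vertex of $C_v$ with at least $|C_w|/q$ red neighbors in $C_w$ for each unembedded neighbor $w$ of $v$, and replace each such $C_w$ by the set of these red neighbors. A candidate set shrinks at most $d$ times, so it always has size at least $nR$. As there is no red $H$, the process gets stuck at some $v$. Then at least $R$ vertices of $C_v$ fail for the same $w$. Let $A$ consist of these vertices and let $B = C_w$.
\end{proof}

Instead of looking for further sparse pairs, we find a blue graph in $A$ at once and then pass to its blue neighbors in $B$. Steps of this kind were used for unordered graphs by Erd\H{o}s and Hajnal~\cite{EH89} and by Conlon~\cite{C13}. Write $F * F$ for two consecutive copies of $F$ with all edges between them.

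\begin{lemma} \label{lem:double}
For every ordered graph $F$ on $k$ vertices,
\[\rord(H, F * F) \leq 2 n^2 (2k)^d \, \rord(H,F).\]
Moreover, if $k \geq d$, then
\[\rord(H, K_{2k-d}) \leq 2 n^2 \lceil 2k/d \rceil^d \binom{k}{d} \rord(H,K_k).\]
\end{lemma}

\begin{proof}
Suppose that there is no red $H$ and apply Lemma~\ref{lem:greedy} with some $q$ and some $R \geq \rord(H,F)$. Then $A$ contains a blue copy $X$ of $F$. There are fewer than $k|B|/q$ red edges between $X$ and $B$, so the set $B'$ of vertices in $B$ with fewer than $2k/q$ red neighbors in $X$ has size at least $R/2$.

For the first bound, take $q = 2k$ and $R = 2\rord(H,F)$. Then all edges between $X$ and $B'$ are blue and $B'$ contains a second blue copy of $F$.

For the second, take $F = K_k$, $q = \lceil 2k/d \rceil$ and $R = 2\binom{k}{d} \rord(H,K_k)$. Each vertex of $B'$ is joined in blue to some $k-d$ vertices of $X$, and at least $\rord(H,K_k)$ vertices of $B'$ are joined in blue to the same $k-d$. A blue $K_k$ among them completes a blue $K_{2k-d}$.
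\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $F_0$ be the edgeless graph on $n$ vertices and $F_{j+1} = F_j * F_j$. Then $H$ is contained in $F_J$, where $J = \lceil \log \chi \rceil \leq 2 \log \chi$. For $j < J$, the graph $F_j$ has at most $n^2$ vertices, so each use of Lemma~\ref{lem:double} costs a factor of at most $(2n^2)^{d+1} \leq n^{6d}$. Since $\rord(H,F_0) \leq n$, we obtain $\rord(H) \leq n^{1 + 6dJ} \leq n^{14 d \log \chi}$.

For the second bound, let $x = 2n/d \geq 2$. The Erd\H{o}s--Szekeres bound $r(K_a, K_b) \leq \binom{a+b-2}{a-1}$ from~\cite{ES35} gives
\[\rord(H, K_{2d}) \leq \binom{n+2d}{2d} \leq (3ex/4)^{2d} \leq x^{6d}.\]
Starting from $k = 2d$, replace $k$ by $2k-d$ until $k \geq n$. Each step doubles $k-d$, so there are at most $\lceil \log(n/d) \rceil \leq \log x$ steps. Note that $x^d \geq 2^{d-1} x \geq 2n$. While $k < n$, each of $2n^2$, $\lceil 2k/d \rceil^d$ and $\binom{k}{d}$ is therefore at most $x^{2d}$. Lemma~\ref{lem:double} now gives $\rord(H) \leq \rord(H,K_n) \leq x^{6d(1 + \log x)} \leq 2^{12 d \log^2 x}$.
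\end{proof}

\section{Open problems}

Bourneuf, Cocquet, Tang and Thomass\'e~\cite{BCTT25} showed that every two-coloring of the complete graph on $[N]$ has a monochromatic complete interval minor of size $2^{\sqrt{\log N} - 1}$, and gave colorings in which the largest has size $2^{O(\sqrt{\log N \log\log N})}$. By Theorem~\ref{thm:marks}, the correct answer is $2^{\Theta(\sqrt{\log N})}$. Both here and for matchings, the constant in the exponent remains unknown.

\begin{problem}
Is there a constant $\alpha$ such that the largest ordered Ramsey number of a matching on $n$ vertices is $n^{(\alpha + o(1)) \log n}$? If so, what is it?
\end{problem}

For $q$ colors, the logarithm of this largest ordered Ramsey number is $O_q((\log n)^q)$ by~\cite{CFLS17} and $\Omega_q((\log n)^q/(\log\log n)^{q-1})$ by~\cite{L26}. Theorem~\ref{thm:sharp} shows that the upper bound has the right order when $q = 2$.

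\begin{problem}
For each fixed $q \geq 3$, are there ordered matchings on $n$ vertices whose $q$-color ordered Ramsey number is $2^{\Omega_q((\log n)^q)}$?
\end{problem}

\end{document}
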